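\documentclass[11pt,reqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\,|\,}

\title{On the multi-time distribution of polynuclear growth\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\begin{abstract}
\noindent We compute the joint distribution of the log-gamma and O'Connell--Yor polymers at any number of space-time points, for arbitrary inhomogeneous parameters and arbitrary initial condition. These models are not determinantal, and the points may be separated in time-like directions. The answer is a matrix element of an explicit product of operators of the quantum Toda chain, which we also write as a contour integral of Gamma functions. The method solves a $q$-deformation of geometric polynuclear growth as well, and it gives the multi-time distribution of the KPZ equation as a limit of explicit integrals.
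\end{abstract}

{\footnotesize
\emph{Keywords}: directed polymers, KPZ equation, multi-time distribution, Whittaker functions\\
\emph{AMS 2020 subject classification}: Primary 60K35, 82C23, 82D60; Secondary 33C15, 33C60.}

\section{Introduction}

Replacing the maximum by a sum in the recursion of polynuclear growth gives its positive temperature version,
\begin{equation}\label{eq:lg}
Z(m,n)=\omega_{m,n}\,\big(Z(m-1,n)+Z(m,n-1)\big),\qquad Z(m,0)=0 .
\end{equation}
We take the variables $1/\omega_{m,n}$ to be independent and Gamma distributed with shape $\alpha_m+b_n>0$. This is the inhomogeneous log-gamma polymer \cite{Se,COSZ}. Its continuous time counterpart is the O'Connell--Yor polymer \cite{OY},
\begin{equation}\label{eq:oy}
Z_n(t)=e^{B_n(t)}\Big(Z_n(0)+\int_0^t e^{-B_n(s)}Z_{n-1}(s)\,ds\Big),\qquad Z_0\equiv0,
\end{equation}
where the $B_n$ are independent Brownian motions with drifts $-b_n$. Both models have the KPZ equation as a scaling limit.

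At zero temperature, Johansson and Rahman \cite{JR22} found the two-time distribution for all parameters and all initial conditions. Their proof manipulates a determinantal transition probability, and \eqref{eq:lg} and \eqref{eq:oy} have none. The aim of this article is to find the distribution of these two models at any number of times.

We treat the two models together. Fix $N$ and real numbers $b_1,\dots,b_N$. The state is a vector $Z\in[0,\infty)^N$, indexed by \emph{levels}. The initial state $z$ is arbitrary with $z_1>0$, which costs no generality because leading zeros remain zero. A \emph{stage} is a finite sequence of independent moves. Each move either applies one column of \eqref{eq:lg} or runs \eqref{eq:oy} for some time. If a stage has total Brownian time $t\ge0$ and column parameters $\alpha_i$, its \emph{symbol} is
\[
g(w)=e^{tw^2/2}\prod_i\Gamma(\alpha_i+w).
\]

Run $r$ stages, with symbols $g_1,\dots,g_r$, and let $Z^k$ be the state at the end of stage $k$. Choose levels $n_1,\dots,n_{r-1}\in\{1,\dots,N\}$, in any order, and put $n_0=0$ and $n_r=N$. We will compute
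\begin{equation}\label{eq:Phi}
\Phi=\E\Big[f_1(Z^1_{n_1})\cdots f_{r-1}(Z^{r-1}_{n_{r-1}})\;e^{-uZ^r_N}\Big],
\end{equation}
where $u>0$ and the $f_k$ are bounded continuous functions on $[0,\infty)$. These expectations determine every finite dimensional distribution, since a final point at level $N$ can always be added to a given set of points.

We allow one more operation. Between stages $k$ and $k+1$, the entries above level $n_k$ are multiplied by a constant $\kappa_k>0$. The usual models have every $\kappa_k=1$. Other values give information about the polymer path.

\paragraph{\textbf{Notation.}}
For a vector $y$ write $|y|=\sum_iy_i$. Put $b_{\le n}=(b_1,\dots,b_n)$ and $b_{>n}=(b_{n+1},\dots,b_N)$. For vectors $\nu,\nu'$ of any lengths, $\Gamma(\nu\pm\nu')$ means $\prod_{i,j}\Gamma(\nu_i\pm\nu'_j)$. A scalar is added to a vector entrywise. Let $\chi(x)=\exp(-e^x)$ and, for $y\in\R^n$ and $x\in\R^{n-1}$,
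\begin{equation}\label{eq:Lambda}
\Lambda_\theta(y,x)=e^{-\theta(|y|-|x|)}\prod_{i=1}^{n-1}\chi(y_i-x_i)\,\chi(x_i-y_{i+1}).
\end{equation}
The Whittaker functions are defined by $\Psi_\emptyset=1$ and $\Psi_{(\nu,\theta)}(y)=\int\Lambda_\theta(y,x)\Psi_\nu(x)\,dx$. The Sklyanin measure in $n$ variables is
\[
\mu(d\lambda)=\frac1{n!}\prod_{i\ne j}\frac1{\Gamma(\lambda_i-\lambda_j)}\prod_{i=1}^n\frac{d\lambda_i}{2\pi\ii}.
\]
Vertical lines are oriented upwards.

Fix $\ell>\max_jb_j$. The spaces $\Hs=L^2(\R^N,e^{-2\ell|y|}dy)$ and $\Hs'=L^2(\R^N,e^{2\ell|y|}dy)$ are dual under $\langle\varphi,\psi\rangle=\int\varphi\psi\,dy$. For $\psi\in\Hs$ and $\lambda\in(\ell+\ii\R)^N$, let $\widehat\psi(\lambda)=\int\psi\,\Psi_\lambda\,dy$. A bounded symmetric function $M(\lambda)$ defines a bounded operator on $\Hs$,
\[
[M]\psi(y)=\int_{(\ell+\ii\R)^N}M(\lambda)\,\widehat\psi(\lambda)\,\Psi_{-\lambda}(y)\,\mu(d\lambda).
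\]

A state $Z$ is encoded by the function $L(\cdot\vt Z)=L_0(\cdot\vt Z)\in\Hs$, where $L_N=1$ and
\begin{equation}\label{eq:L}
L_{j-1}(x\vt Z)=\exp(-Z_je^{-x_1})\int\Lambda_{-b_j}(x,x')\,L_j(x'\vt Z)\,dx',\qquad x\in\R^{N-j+1}.
\end{equation}
For the point-to-point initial condition $z=(1,0,\dots,0)$ one has $\widehat L(\lambda\vt z)=\Gamma(\lambda-b)$.

\paragraph{\textbf{The multi-time distribution.}}
Define
\begin{align}
M_k(\lambda)&=\frac{\Gamma(\lambda-b_{\le n_{k-1}})}{\Gamma(\lambda-b_{\le n_k})}\,\prod_{i=1}^N\frac{g_k(\lambda_i)}{g_k(b_i)},\label{eq:M}\\
F_k\psi(y)&=\kappa_k^{|b_{>n_k}|}\,f_k(e^{y_{n_k}})\;\psi(y_{\le n_k},\,y_{>n_k}-\log\kappa_k),\label{eq:F}\\
V_u(y)&=\exp(-ue^{y_N})\,\Psi_b(y).\notag
\end{align}
When $\kappa_k=1$, the operator $F_k$ is multiplication by $f_k(e^{y_{n_k}})$.

\begin{thm}\label{thm:1}
Suppose $M_1,\dots,M_r$ are bounded on $(\ell+\ii\R)^N$. Then
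\begin{equation}\label{eq:main}
\Phi=\big\langle V_u,\;[M_r]\,F_{r-1}\,[M_{r-1}]\cdots F_1\,[M_1]\,L(\cdot\vt z)\big\rangle .
\end{equation}
The function $M_k$ is bounded if stage $k$ has positive Brownian time, or if it has more than $n_k-n_{k-1}$ columns. Without any boundedness assumption, $\Phi$ is the limit as $t\downarrow0$ of the right side with each $g_k(w)$ multiplied by $e^{tw^2/2}$.
\end{thm}

In words, the polymer is conjugate to the open quantum Toda chain, whose eigenfunctions are the $\Psi_\lambda$. For every $n$ the conjugation can be chosen so that $\log Z_n$ becomes the position of the $n$-th Toda particle. The choices for different $n$ differ by operators that commute with the evolution, and these produce the ratio of Gamma functions in \eqref{eq:M}. For $r=1$ and the point-to-point initial condition, \eqref{eq:main} is the one-point formula of \cite{OC,COSZ}.

\paragraph{\textbf{A contour integral formula.}}
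Write $\widetilde f(s)=\int_0^\infty f(x)x^{s-1}dx$. For a small $\eps>0$ put $\eps_x=\eps(1+x/2r)$.

\begin{thm}\label{thm:2}
Suppose every stage has positive Brownian time and every $f_k$ has compact support in $(0,\infty)$. Then, for all sufficiently small $\eps$,
\begin{align}\label{eq:MB}
\Phi=\int\;&\widehat L(\lambda^1\vt z)\;u^{|b|-|\lambda^r|}\,\Gamma(\lambda^r-b)\prod_{k=1}^rM_k(\lambda^k)\,\mu(d\lambda^k)
\prod_{k=1}^{r-1}\widetilde f_k\big(|\lambda^k|-|\lambda^{k+1}|\big)\,\kappa_k^{|b_{>n_k}|-|\delta^k|}\notag\\
&\times\prod_{k=1}^{r-1}\frac{\Gamma(\lambda^k-\gamma^k)\,\Gamma(\delta^k-\lambda^k)}{\Gamma(\delta^k-\gamma^k)}\cdot
\frac{\Gamma(\gamma^k-\lambda^{k+1})\,\Gamma(\lambda^{k+1}-\delta^k)}{\Gamma(\gamma^k-\delta^k)}\;\mu(d\gamma^k)\,\mu(d\delta^k).
\end{align}
The $n_k-1$ entries of $\gamma^k$ run over $\ell-\eps_k+\ii\R$, and the $N-n_k$ entries of $\delta^k$ run over $\ell+\eps_k+\ii\R$. The $N$ entries of $\lambda^k$ run over $\ell+\eps_{k-1/2}+\ii\R$ together with, when $k>1$, small clockwise circles around the entries of $\gamma^{k-1}$. Once the circles are evaluated as residues, the integral converges absolutely.
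\end{thm}

\paragraph{\textbf{The polymer path.}}
Take $r=2$ and $f_1=1$. Split the total partition function as $Z^{\le}+Z^{>}$, according to whether the path is at a level $\le n_1$ or $>n_1$ at the end of the first stage. By linearity of the evolution,
\[
\Phi=\E\exp(-uZ^{\le}-u\kappa_1Z^{>}).
\]
So Theorem \ref{thm:1} gives the joint law of $(Z^\le,Z^>)$, and with it the law of the quenched probability that the path lies above a given point. For the geodesic of last passage percolation the corresponding problem was solved by Liu \cite{Liu2}.

\paragraph{\textbf{Deformed geometric growth.}}
Theorem \ref{thm:3} in \S\ref{sec:q} is the analogue of Theorem \ref{thm:1} for the geometric $q$-PushTASEP of \cite{MP}. At $q=0$ that model is the inhomogeneous geometric polynuclear growth of \cite{JR22}.

\paragraph{\textbf{Asymptotic considerations.}}
In \S\ref{sec:kpz} the multi-time distribution of the narrow wedge KPZ equation, at arbitrary positions, is expressed as a limit of the integrals \eqref{eq:MB}. The dimension of these integrals grows in the limit. We do not obtain a formula for the KPZ equation that is free of this limit.

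We close with earlier work. At zero temperature, two-time formulas are due to Johansson \cite{Jo17,Jo19}, and multi-time formulas to Baik and Liu \cite{BL}, Johansson and Rahman \cite{JR21} and Liu \cite{Liu}. See \cite{BLL} and \cite[\S1.2]{LLY} for recent extensions to other initial conditions. At positive temperature, the rigorous published formulas that we know concern one point \cite{ACQ,SS,OC,COSZ} or space-like separated points \cite{BC,NZ,Di}. Two times have been studied by the replica method in \cite{Do,DL}.

Our proof starts from the intertwining relations of \cite{OC,COSZ}. Inverting such a relation to reach general initial conditions is an idea of Dieker and Warren \cite{DW} at zero temperature. The shape of \eqref{eq:main} was suggested by \cite{JR22}. There, summation by parts moves difference operators from one determinant to another, and the time-like event becomes a constraint on the $n$-th of $N$ particles. Here a factorization of the Baxter kernel, Lemma \ref{lem:A}, takes the place of summation by parts.

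\section{Computations for the inhomogeneous model}

\subsection{Whittaker functions}

For $x,y\in\R^n$, the Baxter kernel is
\begin{equation}\label{eq:Q}
Q_\theta(y,x)=e^{-\theta(|y|-|x|)}\prod_{i=1}^n\chi(x_i-y_i)\prod_{i=1}^{n-1}\chi(y_i-x_{i+1}).
\end{equation}
We use the following known facts. They can be found in \cite{GLO,St,Ko1} and \cite[\S\S2--3]{OSZ}, with coordinates listed in the opposite order.

\begin{itemize}
\item[(W1)] $\Psi_\nu(y)$ is symmetric and entire in $\nu$, and $|\Psi_\nu|\le\Psi_{\Re\nu}$. For scalars $c$ and $h$,
\[
\Psi_{\nu+c}(y)=e^{-c|y|}\Psi_\nu(y),\qquad \Psi_\nu(y+h)=e^{-h|\nu|}\Psi_\nu(y).
\]
\item[(W2)] If $\Re(\theta+\nu_i)>0$ for all $i$, then
\[
\int Q_\theta(y,x)\Psi_\nu(y)\,dy=\Gamma(\theta+\nu)\Psi_\nu(x),\qquad
\int Q_\theta(y,x)\Psi_{-\nu}(x)\,dx=\Gamma(\theta+\nu)\Psi_{-\nu}(y).
\]
\item[(W3)] (Bump--Stade identity.) If $s>0$ and $\Re(\nu_i+\nu'_j)>0$ for all $i,j$, then
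\[
\int e^{-se^{-y_1}}\Psi_\nu\Psi_{\nu'}\,dy=\int e^{-se^{y_n}}\Psi_{-\nu}\Psi_{-\nu'}\,dy=s^{-|\nu|-|\nu'|}\,\Gamma(\nu+\nu').
\]
\item[(W4)] (Plancherel theorem.) The map $\psi\mapsto\int\psi\Psi_\lambda\,dy$ is unitary from $L^2(\R^n)$ onto the symmetric functions in $L^2((\ii\R)^n,\mu)$. It turns the Toda Hamiltonian $H=-\sum_i\partial_i^2+2\sum_ie^{y_i-y_{i+1}}$ into multiplication by $-\sum_i\lambda_i^2$.
\end{itemize}

By (W1), the Plancherel theorem carries over to $\Hs$ and the line $\ell+\ii\R$, so $[M]$ is well defined and $[M][M']=[MM']$. Suppose $\theta+\ell>0$. After conjugation by $e^{\ell|y|}$, the kernel $Q_\theta$ is dominated by an integrable convolution kernel. Hence $Q_\theta\psi(y)=\int Q_\theta(y,x)\psi(x)\,dx$ is a bounded operator on $\Hs$, and (W2) gives
\begin{equation}\label{eq:Qmult}
Q_\theta=[\Gamma(\theta+\lambda)].
\end{equation}

We also need a growth bound. For every $\eta>0$,
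\begin{equation}\label{eq:growth}
\Psi_0(y)\le C_\eta\prod_i\exp\big(\eta\,|y_i-y_{i+1}|-e^{(y_i-y_{i+1})/2}\big),
\end{equation}
where the bars denote absolute values. This follows by induction on $n$. In \eqref{eq:Lambda}, write $\chi(y_i-x_i)\chi(x_i-y_{i+1})$ as the product of two square roots. The first is at most $\exp(-e^{(y_i-y_{i+1})/2})$. The second confines $x_i$ between $y_i$ and $y_{i+1}$, up to doubly exponential tails.

\subsection{Markovian transition probability}

A \emph{pattern} with top row $y\in\R^N$ is a sequence of rows $y^j\in\R^j$, $0\le j\le N$, with $y^N=y$. Its weight is $\prod_{j=1}^N\Lambda_{b_j}(y^j,y^{j-1})$, and its \emph{edge} is the vector $Z$ with $Z_j=\exp(y^j_j)$. Let $\G(y;dZ)$ be the measure on edges obtained by integrating this weight over $y^1,\dots,y^{N-1}$. It has total mass $\Psi_b(y)$, and
\begin{equation}\label{eq:Z1moment}
\int Z_1^{-p}\,\G(y;dZ)=\Psi_{(b_1+p,b_2,\dots,b_N)}(y).
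\end{equation}
For $\psi\ge0$ write $\G\psi=\int\psi(y)\,\G(y;\cdot)\,dy$.

The only probabilistic input is the following intertwining. If $P$ is the transition kernel of one move, then
\[
\int\G(x;dZ)\,P(Z,\cdot)=\int T(y,x)\,\G(y;\cdot)\,dy .
\]
For a column with parameter $\alpha$, this holds with $T=Q_\alpha/\Gamma(\alpha+b)$ \cite[\S3]{COSZ}. For Brownian time $t$, it holds with $T$ the kernel of $\exp(-\frac t2(H+\sum_jb_j^2))$ \cite[\S9]{OC}. Both kernels are non-negative. By \eqref{eq:Qmult} and (W4), a stage with symbol $g$ therefore acts on measures by
\begin{equation}\label{eq:intertwine}
\G\psi\longmapsto\G\big([\mathsf g]\psi\big),\qquad \mathsf g(\lambda)=\prod_{i=1}^N\frac{g(\lambda_i)}{g(b_i)},\qquad 0\le\psi\in\Hs .
\end{equation}

Next we record the properties of the functions \eqref{eq:L}. The function $L_j(\cdot\vt Z)$ depends only on $Z_{>j}$, and by induction
\begin{equation}\label{eq:Lscale}
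L_j(x\vt\kappa Z)=\kappa^{|b_{>j}|}\,L_j(x-\log\kappa\vt Z).
\end{equation}
Dropping all but the last exponential factor gives
\begin{equation}\label{eq:Lpoint}
0\le L(x\vt Z)\le\exp(-Z_1e^{-x_1})\,\Psi_{-b}(x),
\end{equation}
with equality when $Z_{>1}=0$. So (W3) implies
\begin{equation}\label{eq:Lnorm}
\|L(\cdot\vt Z)\|_\Hs\le C\,Z_1^{-p},\qquad p=\sum_{j}(\ell-b_j).
\end{equation}
By dominated convergence, $Z\mapsto L(\cdot\vt Z)\in\Hs$ is continuous on $\{Z_1>0\}$. By \eqref{eq:Lpoint} and (W3), $\widehat L(\lambda\vt z)$ is analytic where every $\Re\lambda_i>\max_jb_j$, and it is bounded when the real parts stay in a compact subset of that range. Finally, (W3) shows that $V_u\in\Hs'$.

\section{The multi-time distribution}

\subsection{Three lemmas}

The first lemma splits a Baxter kernel into a step that shortens a row and a step that lengthens a row.

\begin{lem}\label{lem:A}
Let $1\le j\le N$. Split $y=(y^-,y^+)\in\R^j\times\R^{N-j}$ and $x=(x^-,x^+)\in\R^{j-1}\times\R^{N-j+1}$. Then
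\[
Q_{-\theta}(x,y)=\Lambda_\theta(y^-,x^-)\;\chi(y^-_j-x^+_1)\;\Lambda_{-\theta}(x^+,y^+).
\]
\end{lem}

\begin{proof}
The left side is $e^{\theta(|x|-|y|)}$ times a factor $\chi(v-v')$ for each consecutive pair $(v,v')$ in the list $y_1,x_1,y_2,x_2,\dots,y_N,x_N$. The pairs up to $y_j$ make up $\Lambda_\theta(y^-,x^-)$. The pairs from $x_j$ onwards make up $\Lambda_{-\theta}(x^+,y^+)$. The only other pair is $(y_j,x_j)$. The exponential factors agree.
\end{proof}

Fix a level $n\in\{1,\dots,N\}$, a bounded continuous $f$ and $\kappa>0$. Let $F$ be the corresponding operator \eqref{eq:F}, and write $Z^\kappa=(Z_{\le n},\kappa Z_{>n})$.

\begin{lem}\label{lem:B}
For $0\le\psi\in\Hs$,
\begin{equation}\label{eq:B}
\int f(Z_n)\,L(\cdot\vt Z^\kappa)\;\G\psi(dZ)=[\Gamma(\lambda-b_{\le n})]\;F\;[\Gamma(\lambda-b_{>n})]\,\psi .
\end{equation}
In particular,
\begin{equation}\label{eq:B0}
\int L(\cdot\vt Z)\;\G\psi(dZ)=[\Gamma(\lambda-b)]\,\psi .
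\end{equation}
\end{lem}

\begin{proof}
By linearity we may take $f\ge0$, so that all integrals below can be interchanged. By \eqref{eq:Qmult}, the right side of \eqref{eq:B} is
\[
Q_{-b_1}\cdots Q_{-b_n}\,F\,Q_{-b_{n+1}}\cdots Q_{-b_N}\,\psi .
\]
We follow this product from right to left. Say that a function on $\R^j\times\R^{N-j}$ has \emph{level $j$ representation} $\pi$ if it equals
\[
(y^-,y^+)\longmapsto\int L_j(y^+\vt Z)\;\pi(y^-;dZ_{>j}).
\]
The function $\psi$ has level $N$ representation $\pi=\psi$.

Apply $Q_{-b_j}$ to a function with level $j$ representation $\pi$. By Lemma \ref{lem:A} and \eqref{eq:L}, integrating over $y^+$ gives
\[
\int dy^-\,\Lambda_{b_j}(y^-,x^-)\int L_{j-1}(x^+\vt Z)\;\pi(y^-;dZ_{>j}),\qquad\text{with }Z_j=\exp(y^-_j).
\]
This is a level $j-1$ representation. It is obtained from $\pi$ by adding the next row $x^-$ of the pattern, with its weight, and recording the edge entry $Z_j$.

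At level $n$, the operator $F$ multiplies $\pi$ by $f(\exp(y^-_n))$, which is $f(Z_n)$. By \eqref{eq:Lscale} it also replaces $Z_{>n}$ by $\kappa Z_{>n}$. Thus at level $0$ the measure $\pi$ is the image of $f(Z_n)\,\G\psi(dZ)$ under $Z\mapsto Z^\kappa$. This proves \eqref{eq:B}. The case $f=1$, $\kappa=1$ is \eqref{eq:B0}.
\end{proof}

The third lemma says that the measures $\G\psi$ separate functions. It will let us pass from them to arbitrary initial conditions.

\begin{lem}\label{lem:C}
Let $U$ be continuous on $(0,\infty)^N$, with $|U(Z)|\le C(1+Z_1^{-p})$. If $\int U(Z)\,\G(y;dZ)=0$ for almost every $y$, then $U=0$.
\end{lem}

\begin{proof}
We use induction on $N$, the case $N=1$ being clear. For $x,y\in\R^{N-1}$ and $h\in\R$,
\[
\Lambda_{b_N}\big((y,h),x\big)=e^{-b_Nh}\,Q_{-b_N}(x,y)\,\chi(x_{N-1}-h).
\]
So for almost every $h$ the hypothesis says that $\int\varphi_h(x)Q_{-b_N}(x,y)\,dx=0$ for almost every $y$, where
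\[
\varphi_h(x)=\chi(x_{N-1}-h)\int U(Z_{\le N-1},e^h)\,\G(x;dZ_{\le N-1}).
\]
By \eqref{eq:Z1moment} and (W3), $\varphi_h$ lies in $L^2(\R^{N-1},e^{2\ell'|x|}dx)$ for large $\ell'$. We have just seen that it annihilates the range of $Q_{-b_N}$ on the dual space. That range is dense, because the multiplier $\Gamma(\lambda-b_N)$ has no zeros. Hence $\varphi_h=0$ almost everywhere. The induction hypothesis gives $U(\cdot,e^h)=0$ for almost every $h$, and continuity finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

\begin{prop}\label{prop:stage}
Let $Z$ be the state after one stage with positive Brownian time, started from $z$ with $z_1>0$. Let $\mathsf g$ be as in \eqref{eq:intertwine}. Then, for every $\varphi\in\Hs'$,
\begin{align}
\E\big[f(Z_n)\,\langle\varphi,L(\cdot\vt Z^\kappa)\rangle\big]
&=\Big\langle\varphi,\;[\Gamma(\lambda-b_{\le n})]\,F\,\Big[\frac{\mathsf g}{\Gamma(\lambda-b_{\le n})}\Big]L(\cdot\vt z)\Big\rangle,\label{eq:stage1}\\
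\E\big[e^{-uZ_N}\big]&=\Big\langle V_u,\;\Big[\frac{\mathsf g}{\Gamma(\lambda-b)}\Big]L(\cdot\vt z)\Big\rangle.\label{eq:stage2}
\end{align}
\end{prop}

\begin{proof}
The Gaussian factor in $\mathsf g$ makes all the multipliers bounded. The stage is a random linear map of $z$, and $Z_1/z_1$ is a product of log-normal and inverse Gamma variables, so it has all negative moments. By \eqref{eq:Lnorm}, both sides of both identities are therefore continuous functions of $z$ on $\{z_1>0\}$, bounded by $C(1+z_1^{-p})$. By Lemma \ref{lem:C}, it is enough to compare their integrals against $\G\psi(dz)$ for continuous $\psi\ge0$ of compact support. Fubini's theorem applies by \eqref{eq:Z1moment} and \eqref{eq:Lnorm}.

By \eqref{eq:intertwine} and \eqref{eq:B}, the left side of \eqref{eq:stage1} integrates to
\[
\big\langle\varphi,\;[\Gamma(\lambda-b_{\le n})]\,F\,[\Gamma(\lambda-b_{>n})]\,[\mathsf g]\,\psi\big\rangle .
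\]
By \eqref{eq:B0}, the right side integrates to the same quantity, since $\Gamma(\lambda-b)=\Gamma(\lambda-b_{\le n})\Gamma(\lambda-b_{>n})$.

Under $\G(y;\cdot)$ one has $Z_N=e^{y_N}$, and the total mass is $\Psi_b(y)$. So the left side of \eqref{eq:stage2} integrates to $\langle V_u,[\mathsf g]\psi\rangle$. By \eqref{eq:B0}, so does the right side.
\end{proof}

Suppose first that every stage has positive Brownian time. By \eqref{eq:stage2}, the conditional expectation of $e^{-uZ^r_N}$, given the state $Z$ at the start of stage $r$, has the form $\langle\varphi,L(\cdot\vt Z)\rangle$ with $\varphi\in\Hs'$. The right side of \eqref{eq:stage1} is again of this form, as a function of $z$. So we can apply the Markov property and \eqref{eq:stage1} to the stages $r-1,r-2,\dots,1$ in turn. In the resulting product, the multipliers between $F_k$ and $F_{k-1}$ combine to
\[
\Big[\frac{\mathsf g_k}{\Gamma(\lambda-b_{\le n_k})}\Big]\,[\Gamma(\lambda-b_{\le n_{k-1}})]=[M_k].
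\]
This is \eqref{eq:main}.

In the general case, append a Brownian move of duration $t$ to each stage. As $t\downarrow0$ the states converge almost surely, so the expectations converge to $\Phi$. If the $M_k$ are bounded, the modified multipliers converge to them pointwise and boundedly. The operators then converge strongly, and \eqref{eq:main} follows.

It remains to check the condition on columns. If stage $k$ has $m$ columns, Stirling's formula bounds $|M_k|$ by a polynomial times
\[
\exp\Big(-\frac\pi2\,(m-n_k+n_{k-1})\sum_i|\Im\lambda_i|\Big),
\]
which is bounded when $m>n_k-n_{k-1}$. \qed

\subsection{Proof of Theorem \ref{thm:2}}

We need the transform of a Whittaker function with one coordinate held fixed. For $n=N$, the next lemma is the transform underlying the Mellin--Barnes recursion of \cite{KL}. Formulas of this type appear in work on local operators of the Toda chain \cite{Sk,Ko2}, and we do not claim it as new. We include a short proof.

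\begin{lem}\label{lem:block}
Let $\nu\in\C^N$, $\gamma\in\C^{n-1}$ and $\delta\in\C^{N-n}$, with $\Re\delta_i<\Re\nu_j<\Re\gamma_k$ for all $i,j,k$. Then the integral
\[
I(\nu;\gamma,\delta)=\iint\Psi_\nu(x,0,x')\,\Psi_{-\gamma}(x)\,\Psi_{-\delta}(x')\,dx\,dx'
\]
converges absolutely and equals $\Gamma(\gamma-\nu)\,\Gamma(\nu-\delta)/\Gamma(\gamma-\delta)$.
\end{lem}

\begin{proof}
For real parameters all the integrands below are positive, and by (W1) they dominate the complex ones. So we may interchange integrals freely. For $\nu'\in\C^{N-1}$ put
\[
J(\nu';\gamma,\delta)=\iint\Psi_{\nu'}(y,y')\,\Psi_{-\gamma}(y)\,\Psi_{-\delta}(y')\,\chi(y_{n-1})\,\chi(-y'_1)\,dy\,dy',
\]
where a factor $\chi$ is omitted if its vector is empty. Listing consecutive pairs as in Lemma \ref{lem:A} gives
\[
\Lambda_\theta\big((x,0,x'),(y,y')\big)=Q_{-\theta}(y,x)\,\chi(y_{n-1})\,\chi(-y'_1)\,Q_\theta(x',y').
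\]
Insert this in the definition of $\Psi_{(\nu',\theta)}$, and integrate over $x$ and $x'$ using (W2). The result is
\begin{equation}\label{eq:IJ}
I\big((\nu',\theta);\gamma,\delta\big)=\Gamma(\gamma-\theta)\,\Gamma(\theta-\delta)\,J(\nu';\gamma,\delta).
\end{equation}

Next let $\delta=(\delta',\theta)$. In $J$, substitute
\[
\Psi_{-\delta}(y')=\int\Lambda_{-\theta}(y',x')\Psi_{-\delta'}(x')\,dx',\qquad
\Gamma(\gamma-\theta)\Psi_{-\gamma}(y)=\int Q_{-\theta}(y,x)\Psi_{-\gamma}(x)\,dx .
\]
The kernels combine, because
\[
Q_{-\theta}(y,x)\,\chi(y_{n-1})\,\chi(-y'_1)\,\Lambda_{-\theta}(y',x')=Q_{-\theta}\big((y,y'),(x,0,x')\big).
\]
Integrating over $(y,y')$ using (W2) gives
\begin{equation}\label{eq:JI}
\Gamma(\gamma-\theta)\,J\big(\nu';\gamma,(\delta',\theta)\big)=\Gamma(\nu'-\theta)\,I(\nu';\gamma,\delta').
\end{equation}
When $\delta$ is empty, $J=\Gamma(\gamma-\nu')$ by (W3). Induction on the length of $\delta$, using \eqref{eq:IJ} and \eqref{eq:JI}, shows that both $I$ and $J$ are given by the stated ratio.
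\end{proof}

The integral of $\Psi_{\lambda'}F_k\Psi_{-\lambda}$ over $\R^N$ need not converge. We therefore insert a convergence factor, evaluate the integral, and then remove the factor by analytic continuation.

\paragraph{\textbf{The convergence factor.}}
Put
\[
\Delta_n(y)=\sum_{j>n}(y_j-y_n)+\sum_{j<n}(y_n-y_j),\qquad F_k^c=e^{-c\Delta_{n_k}}F_k .
\]
The function $\Delta_n$ is a combination of the gaps $y_{i+1}-y_i$, with positive coefficients whose sum is at most $N^2$. So, with $c_0=1/(2N^2)$,
\[
|e^{-c\Delta_n(y)}|\le1+\sum_ie^{(y_i-y_{i+1})/2}\qquad\text{for }0\le\Re c\le c_0 .
\]
Applying (W4) to the quadratic form of $H$ gives
\[
2\sum_i\big\|e^{(y_i-y_{i+1})/2}\,\psi\big\|_\Hs^2\le\int\sum_i(\Im\lambda_i)^2\,|\widehat\psi(\lambda)|^2\,\mu(d\lambda).
\]
Since $M_k$ has Gaussian decay, the operators $F_k^c[M_k]$ are uniformly bounded and strongly continuous for $0\le\Re c\le c_0$, and analytic in the interior of this strip. Let $\Phi(c)$ be the right side of \eqref{eq:main} with each $F_k$ replaced by $F_k^c$. Then $\Phi(c)$ is continuous on the strip, analytic inside it, and $\Phi(0)=\Phi$.

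\paragraph{\textbf{Evaluation for positive $c$.}}
Take $\eps$ so small that $2\eps<\min\{c_0,\;\ell-\max_jb_j,\;1/2\}$, and let $3\eps/2<c<2\eps$. Note that $\eps<\eps_x<3\eps/2$ for $0<x<r$.

If $\psi$ lies in the range of $[M_k]$, then $\widehat\psi\in L^1(\mu)$. The bound \eqref{eq:growth} and the compact support of $f_k$ then justify
\[
\widehat{F_k^c\psi}(\lambda')=\int\mu(d\lambda)\,\widehat\psi(\lambda)\int\Psi_{\lambda'}\,F_k^c\Psi_{-\lambda}\,dy .
\]
Drop the index $k$ from $n$, $f$ and $\kappa$, and write $y=(x+h,\,h,\,x'+h)$ with $x\in\R^{n-1}$. By (W1), the inner integral equals
\[
\kappa^{|b_{>n}|}\,\widetilde f(|\lambda|-|\lambda'|)\iint\Psi_{-\lambda}(x,0,x'-\log\kappa)\cdot e^{c|x|-c|x'|}\,\Psi_{\lambda'}(x,0,x')\,dx\,dx' .
\]
Apply Parseval's identity in $x$ on the line $\Re\gamma=\ell-\eps_k$, and in $x'$ on the line $\Re\delta=\ell+\eps_k$. Since $0<\eps_k<c$, the two factors lie in the required weighted $L^2$ spaces by \eqref{eq:growth}. Lemma \ref{lem:block} gives both of their transforms. The double integral becomes
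\begin{equation}\label{eq:kernel}
\int\kappa^{-|\delta|}\,\frac{\Gamma(\lambda-\gamma)\,\Gamma(\delta-\lambda)}{\Gamma(\delta-\gamma)}\cdot
\frac{\Gamma(\gamma+c-\lambda')\,\Gamma(\lambda'+c-\delta)}{\Gamma(\gamma+2c-\delta)}\;\mu(d\gamma)\,\mu(d\delta).
\end{equation}
Also, (W3) and (W4) give
\[
\langle V_u,\psi\rangle=\int\widehat\psi(\lambda)\,u^{|b|-|\lambda|}\,\Gamma(\lambda-b)\,\mu(d\lambda).
\]
Hence $\Phi(c)$ equals the integral \eqref{eq:MB}, with the shifts by $c$ shown in \eqref{eq:kernel}, and with every $\lambda^k$ on the line $\ell+\ii\R$.

This integral converges absolutely. Let $s_1,\dots,s_{N-1}$ be the imaginary parts of the entries of $\gamma$ and $\delta$. By Stirling's formula, the integrand of \eqref{eq:kernel}, including the Sklyanin densities, is at most a polynomial times
\begin{equation}\label{eq:stirling}
\exp\Big(\pi\sum_{i<j}|s_i-s_j|-\pi N\sum_i|s_i|+C\sum_i\big(|\Im\lambda_i|+|\Im\lambda'_i|\big)\Big).
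\end{equation}
The first two sums together are at most $-2\pi\sum_i|s_i|$. The last sum and the Sklyanin densities of the $\lambda^k$ are absorbed by the Gaussian factors in the $M_k$. The functions $\widetilde f_k$ are entire and bounded on vertical strips.

\paragraph{\textbf{Continuation to $c=0$.}}
For fixed $\gamma$'s and $\delta$'s, move each $\lambda^k$ to the line $\ell+\eps_{k-1/2}+\ii\R$. The only poles crossed are the simple poles $\lambda^{k+1}_i=\gamma^k_j+c$, whose real part lies in $(\ell,\ell+\eps)$. They contribute the clockwise circles. Two variables cannot take the same residue, because the Sklyanin density vanishes when they coincide.

Consider a term in which entries of $\lambda^{k+1}$ have been set equal to $\gamma^k_j+c$ for the indices $j$ in a set $S$. Two kinds of factors in this term could be singular, and both cancel.
\begin{itemize}
\item The factors $\Gamma(\gamma^k_j+2c-\delta^k)$, $j\in S$, cancel against the last denominator in \eqref{eq:kernel}.
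\item The factors $\Gamma(\gamma^k_i-\gamma^k_j)$ with $i\notin S$ and $j\in S$ cancel against the density of $\mu(d\gamma^k)$. Those with $i,j\in S$ cancel against the density of $\mu(d\lambda^{k+1})$.
\end{itemize}

Now let $c$ vary in a small complex neighbourhood of $[0,2\eps)$. The remaining Gamma functions in the numerator have the following arguments.
\begin{itemize}
\item For entries of $\lambda^{k+1}$ that stay on their line, $\gamma^k+c-\lambda^{k+1}$ has real part in $(-1,0)$, and all other arguments have positive real part.
\item For the residues, $\gamma^k_j+c-\gamma^{k+1}$ has real part $\Re c+\eps_{k+1}-\eps_k>0$, and $\delta^{k+1}-\gamma^k_j-c$ has real part $\eps_k+\eps_{k+1}-\Re c>0$. The arguments involving $b$ or the $\alpha_i$ have positive real part by the choice of $\eps$.
\end{itemize}
So no pole meets a contour. The bound \eqref{eq:stirling} holds for each term, locally uniformly in $c$, once the residue values are substituted for the corresponding entries of $\lambda'$.

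The sum of these terms is therefore analytic near $[0,2\eps)$. It agrees with $\Phi(c)$ on $(3\eps/2,2\eps)$, hence on $(0,2\eps)$, and by continuity at $c=0$. At $c=0$ it is \eqref{eq:MB}. \qed

\subsection{Deformed geometric growth}\label{sec:q}

Fix $q\in[0,1)$, and let $\W_N=\{y\in\Z^N:y_1\le\dots\le y_N\}$. The geometric $q$-PushTASEP of Matveev and Petrov \cite{MP} starts from $\Gb(0,\cdot)=z\in\W_N$ and evolves by
\[
\Gb(m,n)=\Gb(m-1,n)+X_{m,n}+Y_{m,n}.
\]
With $a=e^{-\alpha_m-b_n}$, the variable $X_{m,n}$ is independent of the past and takes the value $k\ge0$ with probability $(a;q)_\infty\,a^k/(q;q)_k$. The push $Y_{m,1}$ is zero. For $n>1$ put
\[
c=\Gb(m,n-1)-\Gb(m-1,n-1),\qquad d=\Gb(m-1,n)-\Gb(m-1,n-1).
\]
Given these, the push $Y_{m,n}$ takes the value $s\in\{0,\dots,c\}$ with probability $q^{ds}(q^d;q^{-1})_{c-s}\binom cs_{q^{-1}}$. At $q=0$ this is understood as a limit, so that $Y_{m,n}=(c-d)_+$. The model is then geometric polynuclear growth with rates $e^{-\alpha_m}e^{-b_n}$.

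Make the following replacements in the definitions of $\Lambda$, $Q$, $\Psi$, $\G$, $\Hs$ and $M_k$.
\begin{itemize}
\item Replace $\chi(x)$ by $1/(q;q)_{-x}$, which is zero for $x>0$. Replace $\Gamma(\theta)$ by $1/(e^{-\theta};q)_\infty$.
\item Replace Lebesgue measure on $\R^n$ by the measure on $\W_n$ with weights $D(y)=\prod_i(q;q)_{y_{i+1}-y_i}$.
\item Integrate $\lambda$ over $(\ell+\ii[0,2\pi))^N$, and multiply $\mu$ by $(q;q)_\infty^{N-1}$.
\item Take the edge of a pattern to be $Z_j=y^j_j$.
\end{itemize}
Then $D(y)\Psi_\lambda(y)$ is the $q$-Whittaker polynomial indexed by $y$, in the variables $e^{-\lambda_i}$. Define $L=L_0$ by $L_N=1$ and
\[
L_{j-1}(x\vt Z)=\chi(Z_j-x_1)\sum_{x'}\Lambda_{-b_j}(x,x')\,D(x')\,(q;q)_{x'_1-Z_j}\,L_j(x'\vt Z),
\]
where the factor $(q;q)_{x'_1-Z_j}$ is absent for $j=N$.

\begin{thm}\label{thm:3}
Let $0=m_0\le m_1\le\dots\le m_r$, and let stage $k$ consist of the columns $m_{k-1}<m\le m_k$. Let $f_1,\dots,f_r$ be bounded functions on $\Z$, with $f_r$ vanishing at all large integers. Let $F_k$ be multiplication by $f_k(y_{n_k})$. Then
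\[
\E\prod_{k=1}^rf_k\big(\Gb(m_k,n_k)\big)=\big\langle f_r(y_N)\Psi_b,\;[M_r]\,F_{r-1}\cdots F_1\,[M_1]\,L(\cdot\vt z)\big\rangle .
\]
\end{thm}

\begin{proof}
We check each ingredient of the proof of Theorem \ref{thm:1}. The identity \eqref{eq:Qmult} is the Pieri rule, and the Plancherel theorem is the orthogonality of $q$-Whittaker polynomials on the torus \cite{BC}. The intertwining \eqref{eq:intertwine} holds because the model is the edge of a $q$-randomized RSK dynamics that preserves $q$-Whittaker Gibbs measures \cite{MP}. It extends from partitions to $\W_N$ by translation invariance. Every $M_k$ is bounded, being continuous on a torus.

Lemma \ref{lem:A} is unchanged. In Lemma \ref{lem:B}, the sum over the old row now carries the weight
\[
D(y)=D(y^-)\,D(y^+)\,(q;q)_{y^+_1-y^-_j}.
\]
The first factor belongs to the pattern, and the other two have been included in $L_{j-1}$. So \eqref{eq:B} holds with $\kappa=1$.

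In Lemma \ref{lem:C}, which now concerns functions on $\W_N$, all sums are finite and no growth bound is needed. The relation $\sum_x\varphi_h(x)D(x)Q_{-b_N}(x,y)=0$ involves only those $x$ with $y_i\le x_i\le h$ for all $i$, and the term $x=y$ has coefficient one. By triangularity, $\varphi_h=0$. The induction hypothesis is then applied to $U(\cdot,h)\mathbf 1_{\{Z_{N-1}\le h\}}$.

Finally, $L(x\vt Z)\le C\,\Psi_{-b}(x)\mathbf 1_{\{x_1\ge Z_1\}}$, so $\|L(\cdot\vt Z)\|_\Hs\le Ce^{-pZ_1}$. The entry $Z_1$ never decreases under the dynamics. Also $f_r(y_N)\Psi_b\in\Hs'$, because $\ell>\max_jb_j$. Proposition \ref{prop:stage} and its iteration now go through, with $f_r(y_N)\Psi_b$ in place of $V_u$.
\end{proof}

\section{Asymptotics and scaling limits}\label{sec:kpz}

Let $\mathcal Z(t,x)$ solve the stochastic heat equation
\[
\partial_t\mathcal Z=\tfrac12\partial_x^2\mathcal Z+\mathcal Z\,\xi,\qquad\mathcal Z(0,\cdot)=\delta_0,
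\]
where $\xi$ is space-time white noise. Then $\log\mathcal Z$ is the narrow wedge solution of the KPZ equation. Fix $0<t_1<\dots<t_r$ and $x_1,\dots,x_r\in\R$, and put
\[
X_k=\frac{\mathcal Z(t_k,x_k)}{\E\,\mathcal Z(t_k,x_k)} .
\]
For a large parameter $T$, set $\tau_0=0$ and
\[
\tau_k=t_k\sqrt T,\qquad n_k=\lfloor t_kT+x_k\sqrt T\rfloor+1,\qquad N=n_r,\qquad C_k=\frac{e^{\tau_k/2}\,\tau_k^{\,n_k-1}}{(n_k-1)!}.
\]

\begin{cor}
Let $u>0$, and let $f_1,\dots,f_{r-1}$ be continuous with compact support in $(0,\infty)$. Let $\Phi_T$ be the integral \eqref{eq:MB} with
\[
b=0,\qquad\kappa_k=1,\qquad\widehat L(\lambda\vt z)=\prod_{i=1}^N\Gamma(\lambda_i)^N,\qquad g_k(w)=e^{(\tau_k-\tau_{k-1})w^2/2},
\]
with $\widetilde f_k(s)$ replaced by $C_k^s\widetilde f_k(s)$, and with $u$ replaced by $u/C_r$. Then
\[
\E\big[f_1(X_1)\cdots f_{r-1}(X_{r-1})\,e^{-uX_r}\big]=\lim_{T\to\infty}\Phi_T .
\]
\end{cor}

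\begin{proof}
Consider \eqref{eq:oy} with $b=0$ and $z=(1,0,\dots,0)$. Then $C_k=\E Z_{n_k}(\tau_k)$. For large $T$ the levels $n_k$ increase with $k$, so Theorem \ref{thm:2} applies. It shows that $\Phi_T$ is the expectation in the statement, with $Z_{n_k}(\tau_k)/C_k$ in place of $X_k$. The vector $(Z_{n_k}(\tau_k)/C_k)_{k\le r}$ converges in law to $(X_k)_{k\le r}$. This is the finite dimensional convergence of the O'Connell--Yor polymer proved by Nica \cite{Ni}, taken with one layer and rewritten by Brownian scaling.
\end{proof}

These expectations determine the law of $(X_1,\dots,X_r)$. Since $\mathcal Z$ is continuous, they determine the law of the whole field $\mathcal Z(t,x)$.

\end{document}
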